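# Isoperiodic fibres of meromorphic differentials: connectedness and ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when the space of meromorphic differentials with prescribed periods is connected, for every genus, all pole orders and all periods. We then treat every meromorphic stratum with at least three zeros. There, each non-resonant period character is realized by exactly one isoperiodic leaf in each component of the marked isoresidual fibre. For non-resonant residues, it follows that the isoperiodic foliation is ergodic on each such component whenever there are at least two poles.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g$, and let $P=\{P_1,\dots,P_n\}\subset S$ with $n\ge1$. Put $H=H_1(S\setminus P;\mathbb Z)$. Let $\pi_i$ be the class of a small loop around $P_i$, let $\Pi=\langle\pi_1,\dots,\pi_n\rangle$, and let $\bar H=H/\Pi$. Let $\Gamma$ be the group of automorphisms of $H$ preserving the intersection form and each $\pi_i$. It is an extension of $\mathrm{Sp}(\bar H)$ by the group $\mathrm{Hom}(\bar H,\Pi)$ of *translations*.

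Fix positive integers $\mathbf p=(p_1,\dots,p_n)$. A *marked form of type* $\mathbf p$ consists of:

- a meromorphic 1-form $\omega$ on a compact Riemann surface $X$ of genus $g$, whose poles (again denoted $P_i$) have orders exactly $p_i$;
- an isomorphism $H\cong H_1(X\setminus P;\mathbb Z)$ respecting the intersection form and the $\pi_i$.

Integration defines the period map $\mathrm{Per}$, with values in $\mathrm{Hom}(H,\mathbb C)$. We write $F(\mathbf p,\chi)$ for its fibre over $\chi$. The components of the fibres project to the leaves of the *isoperiodic foliation* of moduli space. We call $r_i=\chi(\pi_i)$ the *residues*, omitting the factor $2\pi i$, and always assume that $r_i\neq0$ when $p_i=1$.

### Previous results

Chenakkod–Faraco–Gupta [CFG] determined which fibres are nonempty, and Chen–Faraco [CF] determined which components of strata they meet. The latter paper poses the problem of connectedness for general pole orders.

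- For holomorphic forms, connectedness and its dynamical consequences are due to McMullen [McM] in genus 2 and 3, and to Calsamiglia–Deroin–Francaviglia [CDF] in general. For holomorphic strata, see Winsor [W1, W2] and Chaika–Weiss [CW].
- Calsamiglia–Deroin [CD] settled the case of two simple poles.
- Arzhakova–Calsamiglia–Deroin [ACD] treated three or more simple poles. They left open the real periods lying in the $\mathbb Q$-span of the residues.
- With a higher-order pole and $g\geq 1$, the results known to me concern a single double pole. Faraco–Tahar–Zhang [FTZ] treated genus one. Krichever–Lando–Skripchenko [KLS] studied real periods, and Nenasheva [N] proved connectedness for injective real periods.
- For meromorphic strata, generic fibres in genus zero are classified in [CGPT]. Chen–Mullane–Salter–Tahar [CMST] pose the open problem of finding conditions under which the foliation is ergodic on an isoresidual fibre of a stratum.

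### New results

Put $D=\sum(p_i-1)P_i$ and $d=\deg D$. Define

$$\deg(\mathbf p,\chi)=\begin{cases} d&\text{if }\chi=0,\\ \frac12\sum|r_i/c|&\text{if } d=0\text{ and }\chi(H)=c\mathbb Z,\\ \infty&\text{otherwise.}\end{cases}$$

In the first two cases this is the degree of the map $\int\omega$, respectively $\exp(\frac{2\pi i}{c}\int\omega)$, from $X$ to $\mathbb P^1$.

**Theorem A.** *The fibre $F(\mathbf p,\chi)$ is nonempty and connected, with exactly two exceptions. It is empty if $g\ge1$ and the degree is $1$. It is disconnected if $g\ge2$ and the degree is $2$.*

The connectedness statement is new for higher-order poles, apart from the cases listed above, and in the case left open in [ACD]. The proof does not use [CD] or [ACD].

Since $\mathrm{Per}$ is open, Theorem A also describes leaf closures. In degree at least 3, the closure of a leaf with character $\chi$ consists of all forms with character in $\overline{\Gamma\chi}$. In the case left open in [ACD] there are two possibilities. Either the period group is cyclic, and the leaf is a closed Hurwitz space. Or the residues generate a dense subgroup of $\mathbb R$, and translations show that the leaf is dense among forms with real periods and the same residues.

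Now prescribe the zeros as well, by a signature $\mu=(m_1,\dots,m_k;-p_1,\dots,-p_n)$ with $m_j\ge1$. Call a homomorphism on $H$ *non-resonant* if it vanishes on no nonzero class of a simple closed curve. Injective homomorphisms are examples. Call residues $\mathbf r$ *non-resonant* if no proper nonempty subsum vanishes. Given such $\mathbf r$, all characters with these residues are non-resonant, outside countably many affine hyperplanes.

**Theorem B.** *Let $k\ge3$, and let $\mathcal H$ be the marked stratum of signature $\mu$, or any covering space of it. Let $\chi$ be non-resonant, with residues $\mathbf r$. Then $\mathrm{Per}^{-1}(\chi)$ meets every component of the locus in $\mathcal H$ with residues $\mathbf r$ in a nonempty connected set.*

In particular, the theorem holds over Teichmüller space. In this generality the bound $k\geq3$ is sharp (Remark 6.2).

**Theorem C.** *Let $k\ge3$, let $\mathbf r$ be non-resonant, and let $\mathcal C_0$ be a component of the locus with residues $\mathbf r$ in the unmarked stratum of signature $\mu$.*

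1. *The monodromy group of $\mathcal C_0$ has finite index in $\Gamma$.*
2. *If $n\ge2$, the isoperiodic foliation is ergodic on $\mathcal C_0$ for the Lebesgue measure class.*
3. *If $n=1$ and $g\ge2$, it is ergodic on every nonzero level set of the invariant $\mathrm{vol}(\chi)=\mathrm{Re}\,\chi\cdot\mathrm{Im}\,\chi$.*

This answers the problem of [CMST] for at least three zeros and non-resonant residues. General strata with two zeros, and resonant characters in strata with multiple zeros, are not treated here.

Several ideas come from earlier work. Symplectic splittings and the transfer from periods to leaves are from [CDF]. The use of homogeneous dynamics goes back to Kapovich [Kap]. Chord diagrams for real periods appear in [KLS] and in Bödigheimer's slit domains. Section 6 is inspired by the "walls have ends" argument of Bridgeland–Smith [BS].

## 2. Preliminaries

We use period coordinates $H^1(X\setminus P,Z;\mathbb C)$ on strata, where $Z$ is the set of zeros. We also use the isoperiodic surgery of breaking up a zero [CF, §3.1].

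**Lemma 2.1.** *On the space of marked nonzero forms with poles of order at most $p_i$, the map $\mathrm{Per}$ is a holomorphic submersion.*

*Proof.* The argument is standard. First-order deformations form the hypercohomology $\mathbb H^1$ of the complex $T_X(-P)\to K_X(D+P)$ given by the Lie derivative of $\omega$. Contraction with $\omega$ maps this complex to $\mathcal O(D)\xrightarrow{d}K_X(D+P)$, whose $\mathbb H^1$ is $H^1(X\setminus P;\mathbb C)$, and induces the derivative of $\mathrm{Per}$. The map of complexes is injective, and its cokernel is a finitely supported sheaf in degree zero. So it is onto on $\mathbb H^1$. ∎

### Strips

We recall the structure of the vertical foliation ([St], [BS, §3]). Cylinders and minimal domains are bounded by vertical saddle connections. The rest of the surface is cut by separatrices into finitely many half-planes and infinite strips.

Call a form with $Z\neq\emptyset$ *regular* if it has no vertical saddle connection. Then there are only half-planes and strips, and each strip contains one saddle connection joining its two sides. These saddle connections form a spine of $X\setminus P$ with vertex set $Z$. Hence they are a basis of $H_1(X\setminus P,Z)$, and their periods can be varied freely in the right half-plane. In particular:

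> **(S)** The imaginary parts of the period coordinates of a regular form can be changed arbitrarily along a straight line, keeping the real parts fixed. The form stays regular.

**Lemma 2.2.** *Let $\chi=u+iv$ with $\ker u=\ker\chi$. If $F(\mathbf p,u)$ is nonempty, or connected, then so is $F(\mathbf p,\chi)$.*

*Proof.* The matrix $A_t=\mathrm{diag}(1,t)$ identifies the fibres over $\chi$ and $u+itv$. So nonemptiness follows from Lemma 2.1.

Regular forms with simple zeros are dense in $F(\mathbf p,\chi)$. Indeed, closed saddle connections cannot be vertical, and the others are made non-vertical by perturbing relative periods. Let $x,x'$ be two such forms. By (S), $A_tx$ and $A_tx'$ converge as $t\to0$ to points of $F(\mathbf p,u)$ with simple zeros. Join the limits by a path of forms with simple zeros in that fibre. By Lemma 2.1, for small $t$ this path deforms to a path from $A_tx$ to $A_tx'$ in the fibre over $u+itv$. Apply $A_t^{-1}$. ∎

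The hypothesis holds after a generic rotation, and then $u$ and $\chi$ have the same degree. A character of finite degree is a multiple of a real one. **So it suffices to prove Theorem A for real $\chi$.**

### Forms with real periods

If $\chi$ is real, the height $h=\mathrm{Im}\int\omega$ is a function on $X\setminus P$. Below all zeros, the surface consists of $d$ *lower half-planes* ($p_i-1$ of them at $P_i$) and of half-cylinders at the *lower* simple poles. The picture above all zeros is similar.

**Chords.** Suppose the form is regular with simple zeros, and let $B$ be a level below all zeros. The two descending separatrices of a zero mark a pair of points on $B$, its *chord*. The surface is recovered from $B\times\mathbb R$ as follows. For each chord, slit the two vertical rays rising from the height of its zero, and reglue them crosswise. These heights can be changed arbitrarily without changing $\chi$.

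Topologically, $\{h<t\}$ consists of a disc for each line of $B$, an annulus for each circle of $B$, and a band for each chord of height less than $t$. Thus any set of chords can be made to span a sublevel set.

**Lemma 2.3 (replacement).** *Let $t$ be a regular value with $Y=\{h<t\}$ connected. Let $\hat Y$ be the form obtained by attaching upper half-planes and half-cylinders to $Y$. Any isoperiodic path starting at $\hat Y$ extends to an isoperiodic path starting at $X$, along which the part $\{h\ge t\}$ is unchanged.*

*Proof.* First insert a tall horizontal band at level $t$, so that the gluing level stays above all zeros along the path. Mark a point on each component of that level. As $\hat Y$ varies, slide these points horizontally so that the integrals between them stay constant. Glue on the upper part by matching the marked points. All periods are constant, and so is the pattern of half-planes around each pole. ∎

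**Stacking.** Let $y$ and $X'$ be forms with real periods. Remove an upper half-cylinder of $y$ and a lower half-cylinder of $X'$ of the same circumference, and glue. We call the result $y*X'$. If $y$ has type $(2)$, we define $y*X'$ in the same way using half-planes. Isoperiodic deformations of either piece, and changes of the gluing translation, give isoperiodic deformations of $y*X'$.

In the half-plane case, $y$ is isomorphic outside a compact set to the exterior of a disc in $\mathbb C$. So $y*X'$ is $X'$ with a large flat disc replaced. It has the same type and residues as $X'$. By carrying the disc around the pole, we can move $y$ to any other lower half-plane of that pole.

## 3. Low genus

**Lemma 3.1.** *For real $\chi$, the fibre $F(\mathbf p,\chi)$ is connected or empty in each of the following cases:*

- (a) *$g=0$, where it is nonempty;*
- (b) *$g=1$, where it is nonempty if $\mathbf p=(2)$ or $(1,1)$ and the degree is at least 2;*
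- (c) *$g=2$, and either $d\ge3$, or $d=2$ and $\chi\ne0$;*
- (d) *$g=2$, $\mathbf p=(2)$ or $(1,1)$, and the degree is at least 3.*

*Proof.* Part (a) follows from partial fractions.

For $g\geq1$, let $\mathcal S$ be the connected complex manifold of marked pairs $(X,P)$. Near $P_i$ write $\omega=df+\frac{r_i}{2\pi i}\frac{dz}{z}$, and regard the polar parts of $f$ as an element of $H^0(\mathcal O(D)/\mathcal O)$. By Riemann's bilinear relations, a form with given $f$ and periods $\chi$ exists if and only if

$$\langle\chi,\eta\rangle=2\pi i\sum\mathrm{Res}(f\eta)\quad\text{for all }\eta\in H^0(K_X),\tag{1}$$

and it is then unique. Here

$$\langle\chi,\eta\rangle=\sum_j\big(\chi(a_j)\eta(b_j)-\chi(b_j)\eta(a_j)\big)+\sum_i r_i\int^{P_i}\eta$$

is the perfect pairing between $H^1(X\setminus P)$ and $H^1(X,P)$.

*The case $d\ge2g-1$.* Here $H^0(K_X-D)=0$, so the solutions of (1) form an affine bundle over $\mathcal S$. The fibre $F$ is the complement of an analytic subset in this bundle.

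*The case $g=1$, $d=0$.* The space $\mathcal S$ consists of the $(\tau,z)\in\mathbb H\times(\mathbb C^n/\mathbb C)$ with $z_i-z_j\notin\mathbb Z+\tau\mathbb Z$ for $i\neq j$, and (1) is one affine equation. So $F$ is the complement of an analytic subset in a convex set.

*The case $g=d=2$, $\chi\neq0$.* By Lemma 2.1, $F$ has pure dimension $n+3=\dim\mathcal S$. Where $D\not\sim K_X$, equation (1) has exactly one solution, and this part of $F$ is connected. On the hypersurface $D\sim K_X$, let $\eta$ have divisor $D$. Solutions exist only if $\langle\chi,\eta\rangle=0$, which is a nontrivial linear equation in the period coordinates of $(X,P,\eta)$. When they exist, they form a line. So this part of $F$ has dimension at most $n+2$ and contains no component.

*The types $(2)$ and $(1,1)$, in degree at least 2.* For type $(2)$, the functional $\langle\chi,\cdot\rangle$ on $H^0(K_X)$ is nonzero because $\chi$ is real. For type $(1,1)$, equation (1) prescribes $P_1-P_2$ as a nonzero point $\zeta$ of the Jacobian, and then determines the class of the path from $P_2$ to $P_1$. This gives the nonemptiness in (b).

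Now let $g=2$, and let $\iota$ be the hyperelliptic involution. For type $(2)$, the pole is either zero of the holomorphic form spanning $\ker\langle\chi,\cdot\rangle$. For type $(1,1)$, the divisor $P_1+\iota P_2$ is the unique effective divisor in the class $K_X+\zeta$. In both cases $F$ is a possibly branched double cover of the Torelli space of closed genus two surfaces, with deck involution $\omega\mapsto-\iota^*\omega$. To prove (d), it suffices to find a fixed point of this involution.

For type $(1,1)$, read periods modulo $\rho=|r_1|$. Since the degree is at least 3, we have $2\chi\neq0$ for either type. Choose a symplectic basis with $2\chi(a_1)\neq0$ and $2\chi(a_2)\neq0$ (Lemma 4.1 below). After changing signs, $\chi(a_j)=\ell_j$ with $\ell_j>0$, and with $\ell_j<\rho/2$ for type $(1,1)$.

Take a genus zero form with upper simple poles of circumferences $\ell_1,\ell_2$ and with the following other poles:

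- for type $(2)$, one double pole;
- for type $(1,1)$, a lower pole of circumference $\rho$ and an upper pole of circumference $\rho-\ell_1-\ell_2$.

Cut it along a level above all zeros. This level has three components. Glue the lower part to its copy rotated by $\pi$, each component to its own copy, with arbitrary twists. The result has genus two. The involution exchanging the copies negates $\omega$ and has quotient a sphere. The twists along the first two circles give $b_1,b_2$ any required periods. This is a fixed point. ∎

## 4. Symplectic splittings

Let $M$ be a unimodular symplectic lattice of rank $2g$. A *splitting* of $M$ is an ordered orthogonal decomposition $V_1\oplus\dots\oplus V_g$ into rank two summands. Given a homomorphism $\phi$ from $M$ to an abelian group, call a splitting *$\phi$-full* if $\phi$ is nonzero on every summand.

**Lemma 4.1.** *For any two nonzero homomorphisms $\phi,\phi'$, some splitting is full for both.*

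*Proof.* A group is not a union of two proper subgroups, so some primitive $a_1$ lies in neither kernel. Extend it to a symplectic basis. For $i\ge2$, let $V_i=\langle a_i+sa_1,\ b_i+ta_1\rangle$ with $s,t\in\{0,1\}$. Each of $\phi,\phi'$ vanishes on $V_i$ for at most one of the four choices, so we can choose one where neither vanishes. Let $V_1\ni a_1$ be the orthogonal complement of these summands. ∎

**Lemma 4.2.** *Let $\ell$ be prime and let $\phi:M\to\mathbb Z/\ell$ be nonzero. Any two $\phi$-full splittings are related by moves that replace two consecutive summands by a $\phi$-full splitting of their sum.*

*Proof.* We may assume $g\ge3$. Every full splitting has symplectic bases $a_i,b_i$ of its summands with $\phi(a_i)=0$ and $\phi(b_i)=1$. So the stabilizer $G$ of $\phi$ in $\mathrm{Sp}(M)$ is transitive on full splittings. Fix one, and let $G_0\subset G$ be the stabilizer of its equivalence class. The moves generate all permutations of the summands, so $G_0$ contains every element of $G$ supported on some $V_i\oplus V_j$. We show that $G_0=G$.

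Write $T_x(z)=z+(x\cdot z)x$. For $x\cdot y=0$ put $E_{x,y}=T_{x+y}T_x^{-1}T_y^{-1}$, so that

$$E_{x,y}(z)=z+(x\cdot z)y+(y\cdot z)x.$$

Let $a=\sum a_i$ and $b=b_g$. Then $G$ is the stabilizer of $a$ modulo $\ell$.

The lattice $M'=\langle a,b\rangle^\perp$ has symplectic basis $a_i,\ b_i-b_g$ for $i<g$. The standard generators $T_{a_i},T_{b_i-b_g},T_{a_i+a_j}$ of $\mathrm{Sp}(M')$ lie in $G_0$. So do $T_a$ and $E_{a,a_1}$, which are products of the $T_{a_i}$ and $E_{a_i,a_j}$. Together these generate the stabilizer of $a$.

Also $T_b^\ell\in G_0$. Conjugating by the stabilizer of $a$ gives $T_{b+x}^\ell\in G_0$, and hence $E_{b,\ell x}\in G_0$, for all $x\in M'$.

It remains to carry any primitive vector $\alpha a+\ell\beta b+\ell y$, with $\alpha\equiv1\pmod\ell$ and $y\in M'$, to $a$. For $x\in M'$ we have

$$E_{a,x}:(\alpha,\beta,y)\mapsto(\alpha+\ell\,x\cdot y,\ \beta,\ y+\beta x),$$
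$$E_{b,\ell x}:(\alpha,\beta,y)\mapsto(\alpha,\ \beta+\ell\,x\cdot y,\ y-\alpha x).$$

Since $M'$ has rank at least 4, we can take a splitting of $M'$ with $y$ in one summand, and choose $x$ primitive in another. The two maps then fix $\alpha,\beta$ and replace the divisibility of $y$ by its gcd with $\beta$, respectively $\alpha$. So we can make $y$ primitive. Now the first map can make $\alpha=1$, the second can make $y=0$, and a power of $T_b^\ell$ makes $\beta=0$. ∎

## 5. Proof of Theorem A

Let $g\ge1$ and let $\chi$ be real. A surface of positive genus has no map of degree one to $\mathbb P^1$, so the fibre is empty in degree one.

### 5.1. Nonzero periods

We fix notation according to the type.

- If $d\ge1$, number the poles so that $p_1\ge2$, and put $\rho=0$.
- If $d=0$, put $\rho=\frac12\sum|r_i|$. Let $\Pi_-$ and $\Pi_+$ be generated by the classes of the lower and upper poles, respectively.

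Let $\bar\chi:H\to\mathbb R/\rho\mathbb Z$ be the reduction of $\chi$. The degree is at least 2 exactly when $\bar\chi\ne0$, and at least 3 exactly when $2\bar\chi\ne0$.

An *admissible splitting* is a $\bar\chi$-full splitting $V_1\oplus\dots\oplus V_g$ of some complement $M$ of $\Pi$ in $H$. The complements generate $H$, so by Lemma 4.1 admissible splittings exist in degree at least 2. By Lemma 3.1(a,b), each one is realized by a *chain* in $F(\mathbf p,\chi)$:

- If $d\ge1$, the chain is $y_1*\dots*y_g*W$. Here $W$ has genus zero and type $\mathbf p$. The form $y_i$ has genus one, type $(2)$ and periods $\chi|_{V_i}$. The stack is attached at $P_1$.
- If $d=0$, the chain is $W_-*y_1*\dots*y_g*W_+$, glued along circles of length $\rho$. The forms $W_-$ and $W_+$ have genus zero and carry the lower and upper poles. The form $y_i$ has genus one, type $(1,1)$ and handle periods $\chi|_{V_i}$.

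This proves nonemptiness. All pieces vary in connected spaces, so the component of a chain depends only on its splitting.

**Step 1: every component contains a chain.** Start from a regular form with simple zeros.

Suppose $d=0$. Make lowest a set of chords forming a spanning tree on the lower circles. This splits off $W_-$. The same argument upside down splits off $W_+$, leaving a form of type $(1,1)$. If its genus is positive, two of its chords interlace. Making them lowest splits off a genus one form of type $(1,1)$, and we continue. The resulting splitting is admissible because no $y_i$ can have degree one.

Suppose $d\ge1$. Put $j=1$ if $d=1$, and $j=\min(g,2)$ otherwise. Choose chords forming a spanning tree on the components of $B$. If $\chi$ vanishes on the surface they span, add a chord creating a nonzero period. Then add chords one at a time until the genus is $j$, and make the chosen chords span a sublevel set $Y$.

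By Lemma 3.1(b,c), the fibre of $\hat Y$ is connected. So $\hat Y$ can be deformed to a chain, with its stack attached at any prescribed lower half-plane. Choose a half-plane that belongs to $P_1$ in $X$. By Lemma 2.3, $X$ deforms to $y_1*X'$.

If $g\ge2$, then $X'$ has nonzero periods. For $d\ge2$ this holds because it contains $y_2$. For $d=1$ it holds because $X'$ cannot have degree one. We conclude by induction on $g$.

**Step 2: moves.** The following changes between admissible splittings preserve the component.

- **(M1)** If $2\bar\chi\neq0$ on $V_i\oplus V_{i+1}$, replace these summands by another splitting of their sum. This is Lemma 3.1(d) applied to $y_i*y_{i+1}$.
- **(M2)** If $d\ge1$, replace $V_g$ by another complement of $\Pi$ in $V_g\oplus\Pi$. If $d=0$, do the same for $V_1$ in $V_1\oplus\Pi_-$, or for $V_g$ in $V_g\oplus\Pi_+$. This is Lemma 3.1(b) applied to the two pieces at that end of the chain.

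**Step 3: in degree at least 3, all admissible splittings are equivalent.** Genus one is covered by Lemma 3.1(b), so let $g\geq2$. Call $M$ *good* if $2\bar\chi|_M\ne0$.

*All admissible splittings of a good $M$ are equivalent.* Choose a nonzero $\phi:M\to\mathbb Z/\ell$ factoring through $2\bar\chi$. It is nonzero on some summand. Applying (M1) and Lemma 4.1 to successive pairs makes the splitting $\phi$-full. Now apply Lemma 4.2.

*Every admissible splitting is equivalent to one of a good $M$.* This is automatic for $d\geq1$. If $d=0$ and $M$ is not good, then $2\bar\chi(\pi_i)\ne0$ for some $i$. Using (M2), add $\pi_i$ to a basis vector of $V_1$ or $V_g$.

*Any two good complements $M,M'$ have equivalent splittings.* Identify both with $\bar H$. By Lemma 4.1, they have $2\bar\chi$-full splittings $(V_i)$ and $(V_i')$ that agree modulo $\Pi$. We replace $V_i$ by $V_i'$ one index at a time. By (M1), the summand being changed can be moved to either end. For $d\ge1$, one move (M2) then suffices.

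For $d=0$, write $V_i'$ as the graph of $s+t$, with $s:V_i\to\Pi_-$ and $t:V_i\to\Pi_+$. Use the moves

$$(0,0)\to(s',0)\to(s',t)\to(s,t).$$

We must choose $s'$ so that the two intermediate summands are admissible. If $\bar\chi(\Pi_-)=0$, any $s'$ works. Otherwise $\bar\chi\circ s'$ takes at least four values as $s'$ varies, and at most two are excluded.

Together with Lemma 3.1(b), this proves all the connectedness assertions for $\chi\neq0$.

### 5.2. Zero periods

Here $F/\Gamma$ is a Hurwitz space of covers of degree $d$ with prescribed profile over $\infty$. It is connected by Kluitmann's theorem [Kl]: the braid group is transitive on tuples of transpositions of given length and product that generate the symmetric group. So $\Gamma$ is transitive on $\pi_0(F)$. For $d\ge3$ we must find a $\Gamma$-invariant component.

**The type $(4)$.** By Lemma 3.1 we may assume $g\ge3$. Take the triple cover with monodromy $(23)$ at a point $t_0$ and $(12)$ at points $t_1,\dots,t_{2g+1}$. The half-twists exchanging $t_i$ and $t_{i+1}$, for $i\geq1$, lift to Dehn twists about a chain of curves $c_1,\dots,c_{2g}$.

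The preimage of a disc containing $t_0,\dots,t_5$ has genus two and connected boundary, and its homology is spanned by $c_1,\dots,c_4$. By Lemma 3.1(c), braids in this disc induce the whole symplectic group of that homology. After composing with full twists of the disc, their lifts fix the boundary and so extend to $X$. The monodromy therefore contains the images of all the Humphries generators. So $F((4),0)$ is connected.

**General types.** A marking of $H$ amounts to a marking of $H_1(X)$ together with lifts of the $P_i$ to the maximal abelian cover, up to a common deck transformation. Allow the $P_i$ to collide. Over the resulting space, consider the vector bundle of forms that are locally $df$ with $f\in\mathcal O(D)$. Let $\bar F$ be the set of nonzero exact forms in this bundle.

Apply Lemma 2.1 to each pattern of collisions and pole orders. It shows that $\bar F$ is a manifold and that $\bar F\setminus F$ is an analytic subset of smaller dimension. Hence $\pi_0(F)=\pi_0(\bar F)$.

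For $d\geq2$, the space $\bar F$ contains the following point. The curve is hyperelliptic, all the lifts of the $P_i$ coincide at a Weierstrass point, and $f$ has degree two. So $F$ is nonempty.

For $d\ge3$, this point lies in a connected copy of $\bar F((4),0)$, which is invariant under a lift of $\mathrm{Sp}(\bar H)$ to $\Gamma$. Let $p_1$ be the largest pole order. All $p_i\geq2$, so for $i\ne1$ we have $d-(p_i-1)\ge2$. Thus $P_i$ can travel around any loop in $X$, with $f$ and the other points fixed, without leaving $\bar F$. These loops generate all translations. So the component of this point is $\Gamma$-invariant.

### 5.3. Degree two

Here $X$ is a curve $y^2=Q(x)$ with $Q$ squarefree, and $\omega$ is a multiple of $dx$ or $dx/x$. The form $dx/y$ is holomorphic and nowhere zero on $X\setminus P$. Its winding numbers define a quadratic refinement $q$ of the mod 2 intersection form on $H$, and $q$ is locally constant on $F$.

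If $F$ were connected, $q$ would be invariant under $T_a$ for all $a\in\ker\chi$. This forces $q(a)=1$ whenever such an $a$ is nonzero in $\bar H/2\bar H$. The group $\chi(H)$ has rank at most one. So for $g\geq2$ we can choose primitive $a,a'\in\ker\chi$ in two different summands of a splitting. Then $q(a+a')=q(a)+q(a')=0$, a contradiction. This proves Theorem A. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *Let $k\geq3$, and let $U\subset\mathrm{Hom}(H,\mathbb R)$ be either*

- (I) *the open set given by prescribing the sign of $u(\pi_i)$ at each simple pole, or*
- (II) *a single non-resonant homomorphism $u$.*

*Put $\mathcal A=\{x\in\mathcal H:\mathrm{Re\,Per}(x)\in U\}$. For any $v\in\mathrm{Hom}(H,\mathbb R)$, put $\mathcal A_v=\{x\in\mathcal A:\mathrm{Im\,Per}(x)=v\}$. Then $\pi_0(\mathcal A_v)\to\pi_0(\mathcal A)$ is injective.*

**Deduction of Theorem B.** Rotate so that $u=\mathrm{Re}\,\chi$ and $v=\mathrm{Im}\,\chi$ are both non-resonant. Let $\mathcal C$ be a component of the locus with residues $\mathbf r$.

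A general point of $\mathcal C$ is regular. By (S), we can change its imaginary absolute periods to $v$ with the residues fixed. Perturb the relative periods to remove horizontal saddle connections. Then apply (S) in the horizontal direction to change the real absolute periods to $u$. So $\mathcal C$ contains a form with periods $\chi$.

Two such forms are joined in $\mathcal C$, hence in a set $\mathcal A$ of type (I). By the proposition, they are joined in $\{\mathrm{Im\,Per}=v\}$. By case (II), with the two axes exchanged, they are joined in $\mathrm{Per}^{-1}(\chi)$. ∎

We now prove the proposition.

### Step 1. A locally defined invariant

For regular $x\in\mathcal A$, the deformations (S) of $x$ that lie in $\mathcal A_v$ are parametrized by a nonempty affine space. They therefore determine a component $\Phi(x)\in\pi_0(\mathcal A_v)$. Regular points are dense in both $\mathcal A$ and $\mathcal A_v$. So it suffices to prove that $\Phi$ is constant on each component of $\mathcal A$.

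Call $x$ *removable* if $\Phi$ is constant on the regular points near $x$. Let $\xi_x:H_1(X\setminus P,Z)\to\mathbb R$ be the real part of the relative periods. Call $x$ *generic* if $\ker\xi_x$ has rank at most one, where in case (II) the rank is taken modulo $\ker u$.

In a chart of $\mathcal A$, the non-generic points form a countable union of affine subspaces of codimension at least two. Paths can avoid such a set. Hence:

> **(∗)** If every generic point of a connected open set $O\subset\mathcal A$ is removable, then $\Phi$ is constant on the regular points of $O$.

So we must show that all generic points are removable.

Suppose first that $x$ is regular, or that it has just one vertical saddle connection $e$, with distinct endpoints. Shearing the strips realizes every imaginary deformation that vanishes on $e$. Since $e$ is not an absolute class, some straight path $x+it\eta$, $0\le t\le1$, exists and ends in $\mathcal A_v$. For $x'$ near $x$ there is a nearby path $x'+it\eta'$ ending in $\mathcal A_v$, in the same component. If $x'$ is regular, that component is $\Phi(x')$. So $x$ is removable.

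### Step 2. The shape of a generic wall

For $x\in\mathcal A$, let $K(x)$ be the union of the zeros and of the vertical leaves that tend to a pole in neither direction. Every leaf passing close enough to a pole tends to it in some direction, because residues at simple poles have nonzero real part. Tending to a pole is an open condition on the point and the form. Hence $K(x)$ is compact and *upper semicontinuous*: any neighbourhood of $K(x)$ contains $K(x')$ for $x'$ near $x$. This remains true if zeros are broken up.

Let $x$ be generic, with vertical saddle connections $e_1,\dots,e_s$ oriented upward, where $s\geq1$. *They are all homologous in $H_1(X\setminus P,Z)$.*

- In case (I), they are primitive classes in a group of rank one, with positive imaginary periods.
- In case (II), none is closed, by non-resonance. They all join the same two zeros, by genericity. Any two then form a simple closed curve of real period zero, which must be null-homologous.

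Consider the dual graph of $\bigcup e_i$, with all regions containing poles merged into one vertex. By duality, each cycle in this graph crosses all the $e_i$ with the same multiplicity, and some cycle crosses them. So the graph is a single oriented cycle.

We can therefore number the $e_i$ so that a pole-free region lies between $e_i$ and $e_{i+1}$, while the left side of $e_1$ and the right side of $e_s$ face regions with poles. Let $R$ be the union of the $e_i$ and the closures of the pole-free regions. It is connected, and $K(x)=R\cup Z$.

Let $N$ be a regular neighbourhood of $R$. If $s=1$ and $e_1$ is not closed, then $N$ is a disc. Otherwise there are two possibilities.

- $\partial N$ has two components, homotopic to the closed geodesics $e_1$ and $e_s$. The angle on the left of $e_1$ exceeds $\pi$, since no vertical cylinder lies there. So does the angle on the right of $e_s$.
- $\partial N$ is connected and homotopic to $e_1e_s^{-1}$, with $s\ge2$. This is a closed geodesic with two U-turns. At each of them both angles are at least $2\pi$.

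In these cases the boundary curves are not contractible in $X\setminus P$.

Define $\kappa(x)=3\,\mathrm{genus}(N)+\#\pi_0(\partial N)$. A connected subsurface of $N$ with non-contractible boundary curves has smaller $\kappa$, unless it is isotopic to $N$.

### Step 3. Induction on $\kappa$

The case $\kappa=1$ was treated in Step 1. Let $x_0$ be generic with $\kappa(x_0)\ge2$, and let $c$ be the component of $\partial N$ running along the left of $e_1$. Let $L$ be the hyperplane $\mathrm{Re}\int_{e_1}\omega=0$ in $\mathcal A$. Let $\mathcal W$ be the set of forms on which the class of $c$ has a vertical geodesic representative. Both are defined locally, by continuation along the path below.

We shall construct a path $x_t$ in $L$, $0\le t\le1$, with these properties:

1. $K(x_t)$ lies in a disjoint union of discs and a subsurface isotopic to $N$ in $X\setminus P$.
2. Near each $x_t$, we have $\mathcal W\subset L$.
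3. Near $x_1$, the set $\mathcal W$ lies in a closed half of $L$ whose boundary passes through $x_1$.

This suffices. By property 1 and semicontinuity, a generic point near $x_t$ is regular, or has smaller $\kappa$, or lies in $\mathcal W$. By induction, property 2 and (∗), the function $\Phi$ is constant on each side of $L$ in a small ball about $x_t$. Whether the two values agree is a locally constant condition in $t$. They agree at $t=1$, by property 3 and (∗). So they agree at $t=0$, and $x_0$ is removable.

Along our path, $e_1$ and $e_s$ will persist for $t<1$, with constant angles at their endpoints. At $t=1$ they may pass through further zeros. This gives property 2. Indeed, if $c\simeq e_1$, it is immediate. If $c\simeq e_1e_s^{-1}$, nearby geodesic representatives still pass through both U-turns, and the part between them is homotopic to $e_1$.

For property 3 we shall arrange the following.

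> **(†)** On $x_1$, the path $e_1$ passes through a zero $z'$ in its interior. The geodesic $c$ has an angle greater than $\pi$ on one side at $z'$, and on the opposite side at an endpoint $z$ of $e_1$. The function $\mathrm{Re}\int_z^{z'}\omega$ is not constant on $L$.

To see that (†) implies property 3, recall that the flat metric is complete and locally CAT(0). The geodesic in (†) bounds no cylinder, so it is unique in its class. Geodesic representatives on nearby forms are therefore close to it.

A vertical line that passes a zero on a side with angle greater than $\pi$ leaves along a different separatrix. So a nearby vertical representative must pass through $z'$ or on the side away from its large angle, and likewise at $z$. This imposes a fixed weak sign on $\mathrm{Re}\int_z^{z'}\omega$, which is property 3.

### Step 4. Construction of the path

First perturb the imaginary parts so that there are no horizontal saddle connections. By (S) in the horizontal direction, straight deformations of the real parts then exist for all time.

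**Case 1: type (I), with $s\ge2$.** Compress $R$ horizontally by the factor $1-t$, leaving its complement unchanged. This is a straight deformation of the real parts, so it exists up to $t=1$. It preserves the residues, and property 1 holds because the complement of $R$ is unchanged.

Consider the leftward horizontal separatrix that enters $R$ at an endpoint $z'$ of $e_s$. It tends to a pole, so it leaves $R$ through an interior point of $e_1$. At $t=1$ this segment has shrunk to a point. Then $z'$ lies on $e_1$, with angle $\pi$ on the left and at least $3\pi$ on the right. At $z$, the angle on the left exceeds $\pi$. The function $\mathrm{Re}\int_z^{z'}\omega$ varies along the path. So (†) holds.

**Case 2: type (II), with a third zero $z'$ in $R$.** Move $z'$ horizontally to the left, keeping the absolute periods fixed. This surgery is supported on the leftward separatrices of $z'$, all of which leave $R$ through $e_1$. Stop when $z'$ first reaches $e_1$. The complement of $R$ is unchanged, and (†) holds as in Case 1.

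**Case 3: the remaining cases.** Either we are in type (I) and $R$ is a single closed saddle connection, or we are in type (II) and $R$ contains only two zeros. Since $k\ge3$, some zero lies outside $R$. By connectedness, some vertical strip has a zero of $R$ on one side and an outside zero on the other.

Move all zeros of $R$ horizontally together, so as to narrow this strip. The absolute periods are fixed, and only the widths of strips between $R$ and outside zeros change.

*Exactly one strip collapses first.* Otherwise two such strips have the same width, and saddle connections $f,f'$ crossing them satisfy $f-f'\in\ker\xi_{x_0}$.

- In type (I), this contradicts genericity. The class $f-f'$ crosses the vertical leaves of one strip, whereas $e_1$ does not.
- In type (II), genericity forces $f$ and $f'$ to end at the same outside zero. Together with $e_1$ if necessary, they form a simple closed curve of real period zero. It crosses a vertical leaf running from pole to pole exactly once, so it is nonzero in $H$. This contradicts non-resonance.

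Let $f$ cross the collapsing strip, from $z\in R$ to an outside zero $z'$. Shear the strip to make $f$ horizontal, and stop the motion when $f$ is very short. The form is now obtained by breaking up a zero of the limiting form $x_*$, in which $z$ and $z'$ have merged. Up to and including $x_*$, the set $K$ consists of $R$ and the zeros.

Now rotate $z'$ around $z$ along a small circle, keeping the absolute periods and the other zeros fixed. These forms remain close to $x_*$, so property 1 follows from semicontinuity. The $e_i$ persist until $f$ first lies along one of them. It meets either the left side of $e_1$ or the right side of $e_s$. By left–right symmetry, we may assume the former.

At that moment $z'$ lies on $e_1$, with angle $\pi$ on the right and at least $3\pi$ on the left. The angle on the right at $z$ exceeds $\pi$: either $s=1$, or $z$ is a U-turn. Finally, $z'$ can be moved horizontally within $L$. So (†) holds.

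This proves Proposition 6.1 and Theorem B. ∎

**Remark 6.2.** Take $\mu=(1,1;-1,-1)$ and a real non-resonant $\chi$. By equation (1), $F((1,1),\chi)$ is a copy of $\mathbb H$. Its preimage over the Teichmüller space of the twice-punctured torus therefore has infinitely many components, while the isoresidual locus there is connected. So Theorem B fails for $k=2$.

## 7. Proof of Theorem C

For $g=0$, the component $\mathcal C_0$ is a single leaf and $\Gamma$ is trivial. Let $g\geq1$. Let $\mathcal C$ be a marked component over $\mathcal C_0$, and let $G\subset\Gamma$ be its stabilizer. Let $G'\supset G$ be the stabilizer of the component of the marked stratum containing $\mathcal C$. Bars denote images in $\mathrm{Sp}(\bar H)$.

We use the following known facts.

- A dominant morphism of smooth connected varieties has image of finite index on fundamental groups.
- Suppose a set of vectors spans $\bar H\otimes\mathbb Q$ and has connected intersection graph. Then nontrivial transvections in these directions generate a Zariski dense subgroup of $\mathrm{Sp}_{2g}$ [McL].
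- For $g\ge2$, a Zariski dense subgroup of $\mathrm{Sp}(2g,\mathbb Z)$ has finite index if it contains two transvections with orthogonal, linearly independent directions. This is the Singh–Venkataramana criterion [SV], in the form [BDN, Lemma 1].
- For $g\ge2$, let $\Lambda\subset\mathrm{Sp}(2g,\mathbb Z)$ have finite index. Then infinite normal subgroups of $\Lambda$ have finite index, and $H^1(\Lambda,\mathbb Q^{2g})=0$ [Mar].

**Normality.** Rotate so that the real and imaginary parts of $\mathbf r$ are non-resonant. Let $\mathcal A^0$ be the component containing $\mathcal C$ of the corresponding set of type (I). The deduction of Theorem B shows that $\mathcal A^0$ contains only one component of the locus with residues $\mathbf r$, and likewise for all nearby residues. So $G$ is the stabilizer of $\mathcal A^0$, and it does not change when $\mathbf r$ is perturbed.

Over a Zariski open set of residues, the residue map is a locally trivial fibration. The homotopy exact sequence then shows that $G$ is normal in $G'$.

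**Twists.** Take a regular form in $\mathcal A^0$, and a connected subgraph $J$ of its spine. Shrinking the edges of $J$ produces a two-level multi-scale differential with $J$ on the lower level. The local monodromy that rotates this level is a product of positive powers of the Dehn twists about the boundary curves of a neighbourhood of $J$ [BCGGM].

This multitwist lies in $G'$. If no boundary curve is peripheral, the residues at simple poles stay nearly constant during the rotation. The loop then stays in $\mathcal A^0$, and the multitwist lies in $G$.

Choose a spanning tree $T$ of the spine. The other edges give a basis $\{e_i\}$ of $H$ consisting of simple closed curves, with intersection numbers $0$ or $\pm1$. Taking $J=T\cup e_i$, we see that $G$ contains a nonzero power of $T_{e_i}$ whenever $e_i\notin\Pi$.

**The group $G'$ has finite index.** For $g=1$, each component of the stratum dominates $\mathcal M_{1,n}$, by Abel's theorem. This gives the claim.

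Let $g\ge2$. Let $\Delta$ be the set of $x\in H\setminus\Pi$ such that $G'$ contains a nonzero power of $T_x$. If $e_i\cdot e_j=0$, then $J=T\cup e_i\cup e_j$ thickens to a pair of pants, so one of $e_i\pm e_j$ lies in $\Delta\cup\Pi$. These classes and the $e_i$ provide a subset of $\Delta$ that spans $H\otimes\mathbb Q$ and has connected intersection graph. So $\bar G'$ is Zariski dense.

Choose edges with $e_1\cdot e_2=\pm1$ and with $e_3$ independent of $e_1,e_2$ modulo $\Pi$. Then $T\cup e_1\cup e_2\cup e_3$ thickens to a torus with two holes. Its boundary class lies in $\Delta$, is orthogonal to $e_1$, and is independent of $e_1$ modulo $\Pi$. So $\bar G'$ has finite index.

By irreducibility, the translations in $G'$ span $\mathrm{Hom}(\bar H,\Pi')$ for some subspace $\Pi'\subset\Pi_{\mathbb Q}$. The group $G'$ acts on $H_{\mathbb Q}/\Pi'$ through $\bar G'$. Since $H^1$ vanishes, $\Pi_{\mathbb Q}/\Pi'$ has an invariant complement. This complement is invariant under a power of $T_x$, and so contains $x$, for every $x\in\Delta$. As $\Delta$ spans, $\Pi'=\Pi_{\mathbb Q}$. Hence $G'$ has finite index.

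**The group $G$ has finite index.** The group $\bar G$ is infinite and normal in $\bar G'$. For $g\ge2$, it therefore has finite index. For $g=1$, it has finite index because $\mathcal C_0\to\mathcal M_{1,1}$ is nonconstant, hence dominant. Commutators of elements of $G$ with translations in $G'$ lie in $G$, and they generate a group of translations of finite index. This proves part (1).

**Ergodicity.** The map $\mathrm{Per}$ is a submersion from $\mathcal C$ to the affine space of characters with residues $\mathbf r$. By Theorem B, almost all its fibres are nonempty and connected. So, up to null sets, a measurable union of leaves in $\mathcal C_0$ comes from a $G$-invariant set of characters. For $n=1$, the same holds on each nonzero volume level. It remains to prove that $G$ acts ergodically on characters. We use Moore's duality principle and the Howe–Moore theorem [Z].

Suppose $n=1$ and $g\ge2$. A nonzero volume level is the homogeneous space $\mathrm{Sp}_{2g}(\mathbb R)/\mathrm{Sp}_{2g-2}(\mathbb R)$. The stabilizer is noncompact, so the lattice $G$ acts ergodically.

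Suppose $n\ge2$. Normalize $r_1=1$, and use a complement of $\Pi$ to identify characters with $\mathbb R^{2g}\times i\mathbb R^{2g}$. By part (1), $G$ contains a lattice $\Lambda$ of $\mathbf G=\mathrm{Sp}_{2g}(\mathbb R)\ltimes\mathbb R^{2g}$, where the translations act on the real part.

The group $\mathbf G$ is transitive on the characters with nonzero imaginary part. The stabilizer $Q$ of a purely imaginary point is a noncompact subgroup of $\mathrm{Sp}_{2g}(\mathbb R)$. A $Q$-invariant vector in $L^2(\mathbf G/\Lambda)$ is $\mathrm{Sp}_{2g}(\mathbb R)$-invariant by Howe–Moore, and then $\mathbf G$-invariant by Mautner's lemma. So $Q$ is ergodic on $\mathbf G/\Lambda$. By duality, $\Lambda$ is ergodic on $\mathbf G/Q$. ∎
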